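\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,enumitem,amssymb,mathtools}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\ran}{ran}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[lemma]{Assumption}
\numberwithin{equation}{section}

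\begin{document}
\title[Bounded eigenfunction bases on compact Lie groups]{Uniformly bounded eigenfunction bases on compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every compact Lie group with a bi-invariant metric is shown to have a uniformly bounded orthonormal basis of real Laplace eigenfunctions. More precisely, the space of matrix coefficients of each irreducible representation has an orthonormal basis bounded by a constant that depends only on the group. This settles, for bi-invariant metrics, the problem of Toth and Zelditch of deciding which manifolds have such a basis. The result appears to be new for every simple group of rank at least two. The proof builds on the passage from entropy estimates to orthonormal bases with square-summable supremum norms, used for stochastic PDEs by Benth, Lord, Di Nunno and Petersson. First, this passage is sharpened so that only the entropy in excess of the dimension is paid for. Second, every irreducible representation is given an orthonormal basis whose orbits have, on average, bounded excess entropy. The estimates hold uniformly in the highest weight, including on and near the walls of the Weyl chamber.
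\end{abstract}

\maketitle

\section{Introduction}

This paper proves that the Peter--Weyl decomposition of a compact Lie group can be spanned by uniformly bounded orthonormal functions. We first describe the history of the problem and the idea we start from, and then list the results.

\subsection{Bounded eigenfunctions on compact manifolds}
On a flat torus, the exponentials form an orthonormal basis (ONB) of Laplace eigenfunctions of constant modulus. Toth and Zelditch~\cite{TZ02} asked which compact Riemannian manifolds have a uniformly bounded ONB of eigenfunctions. Under assumptions of complete integrability and bounded multiplicity, they showed that only flat manifolds do. Large multiplicities leave much freedom in the choice of basis, but a random choice does not exploit it well enough. On spheres it gives supremum norms of the order of the square root of the logarithm of the eigenvalue, see \cite{V97,BL13}.

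A parallel question of Rudin concerns homogeneous holomorphic polynomials on the unit sphere of $\mathbb{C}^n$. Bourgain found bounded bases for $n=2$ and $n=3$ \cite{B85,B16}, and large bounded orthonormal systems were obtained in \cite{S15,MO15}. Rudin's question has now been answered in every dimension \cite{GFR26,WZZ26}. Very recently, uniformly bounded bases of real spherical harmonics were constructed in dimensions three and higher, see \cite{HWZZ26} and also~\cite{SH26}. These are the results closest to ours. They cover the group $\mathrm{SU}(2)=S^3$ and, by taking products, the connected groups whose simple factors all have rank one.

\subsection{The problem on a compact Lie group}
Let $G$ be a compact Lie group and let $\pi$ be an irreducible unitary representation of dimension $d$. Its matrix coefficients span a space $\cM_\pi\subset L^2(G)$ of dimension $d^2$, on which the Laplacian of any bi-invariant metric acts as a scalar. The usual ONB of $\cM_\pi$ contains functions with the value $\sqrt d$ at the identity. Randomization, in the spirit of~\cite{MP81}, lowers the supremum norms to the order $\sqrt{\log d}$. We know of no better bound for any simple group of rank at least two, such as $\mathrm{SU}(3)$.

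Our starting point is an idea from the numerical analysis of stochastic PDEs. Benth, Lord, Di Nunno and Petersson~\cite{BLDP22} obtain pointwise estimates, sharper than those from Sobolev embeddings, by choosing an ONB $(e_j)$ of a reproducing kernel Hilbert space with
\begin{equation}\label{eq:square-sum}
\sum_j\|e_j\|_\infty^2<\infty.
\end{equation}
They produce the basis from entropy estimates. These show that the associated Gaussian field is bounded, and a theorem going back to Kwapie\'n and Szyma\'nski~\cite{KS80} then yields~\eqref{eq:square-sum}.

The same sum governs our problem. An $n$-dimensional space of functions has an ONB with supremum norms $O(1)$ precisely when it has one for which the sum is $O(n)$, see Lemma~\ref{lem:absorption}. The Gaussian argument bounds the sum by the second moment of a Gaussian supremum, which is too large by a logarithm. We remove this loss in two steps.

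\subsection{Contributions of this paper}
The first step concerns a general set of unit vectors in a Hilbert space of dimension $d$. Dudley's bound for the Gaussian supremum involves the logarithm of the covering numbers of the set. For a set that carries a suitable isotropic measure, we
\begin{enumerate}[label=(\roman*)]
\item \textit{construct an ONB for which the covering numbers enter only after division by $d$} (Theorem~\ref{thm:entropy}).
\end{enumerate}
This cannot be applied to $\cM_\pi$ as a whole, since its point evaluations in general have covering numbers much larger than $d^2$. We split $\cM_\pi$ instead. Each ONB $(v_j)$ of the representation space $V$ gives an orthogonal decomposition of $\cM_\pi$ into the blocks
\[
\{g\mapsto\ip{u}{\pi(g)v_j}:u\in V\},\qquad j=1,\dots,d.
\]
The point evaluations of the $j$th block form the orbit of $v_j$. In the second step, we
\begin{enumerate}[label=(\roman*),resume]
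\item \textit{find an ONB of $V$ whose orbits have covering numbers of order $d$}, in an averaged sense and uniformly in $\pi$ (Theorem~\ref{thm:orbits}).
\end{enumerate}
The uniformity is the difficulty specific to higher rank, where the geometry of the orbit of a highest weight vector has several unrelated scales. Combining the two steps, we
\begin{enumerate}[label=(\roman*),resume]
\item \textit{prove that every $\cM_\pi$ has an ONB bounded by a constant depending only on $G$}, and that $L^2(G)$ has a uniformly bounded ONB of real Laplace eigenfunctions (Theorem~\ref{thm:main}).
\end{enumerate}
The group need not be connected or semisimple. As a consequence, we
\begin{enumerate}[label=(\roman*),resume]
\item \textit{obtain~\eqref{eq:square-sum} for every continuous bi-invariant covariance kernel on $G$}, with a Karhunen--Lo\`eve basis and without any smoothness assumption (Corollary~\ref{cor:kernels}).
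\end{enumerate}

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation and recalls the standard facts we need. The two steps above are carried out in Sections~\ref{sec:entropy} and~\ref{sec:localized}, which are independent of each other. They are combined in Section~\ref{sec:main}. Section~\ref{sec:discussion} discusses the origin of the techniques and the questions that remain.

\section{Preliminaries}\label{sec:prelim}

Here we collect the tools that are used without proof, together with one elementary lemma.

\subsection{Notation and operator theory}
Hilbert spaces are complex unless we say otherwise. Inner products are linear in the first argument, the Hilbert norm of a vector is written $|\cdot|$, and $B(x,\epsilon)$ is a closed ball. The Hilbert--Schmidt norm is $\hs{\cdot}$ and $\T$ is the unit circle. Haar measures have total mass one. We write $s\lesssim t$ if $s\le Ct$ for a constant $C$ that depends only on the parameters allowed in the statement being proved. Constants never depend on a representation or on the dimension of a Hilbert space.

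We use Ky Fan's maximum principle in the following form. Let $T$ be a positive semidefinite operator of finite rank. Among orthogonal projections $Q$ of rank $n$, the quantity $\trace(TQ)$ is maximized by the projection onto $n$ orthonormal eigenvectors of $T$ with the largest eigenvalues. We also use Pr\'ekopa's theorem~\cite{P73}, by which the marginals of a log-concave function are log-concave. Note that an even log-concave function on $\R$ is non-increasing on $[0,\infty)$.

\subsection{Representations of compact groups}\label{subsec:reps}
The facts in this subsection can be found in~\cite{BD85}. Let $\pi$ be an irreducible unitary representation of a compact Lie group $G$ on a space $V$ of dimension $d$. Put
\[
f_{u,v}(g):=\sqrt d\,\ip{u}{\pi(g)v},\qquad \cM_\pi:=\operatorname{span}\{f_{u,v}:u,v\in V\}.
\]
The Schur orthogonality relations read
\begin{equation}\label{eq:schur}
\ip{f_{u,v}}{f_{u',v'}}_{L^2(G)}=\ip{u}{u'}\ip{v'}{v}.
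\end{equation}
By the Peter--Weyl theorem, $L^2(G)$ is the orthogonal sum of the spaces $\cM_\pi$ over the equivalence classes of $\pi$. These spaces are irreducible and pairwise inequivalent under the action of $G\times G$ by translations. An operator commuting with left and right translations is therefore a scalar on each of them.

Complex conjugation maps $\cM_\pi$ onto $\cM_{\bar\pi}$, where $\bar\pi$ is the conjugate representation. If $\bar\pi$ is equivalent to $\pi$, there is an antiunitary operator $J$ on $V$ that commutes with $\pi$ and satisfies $J^2=\pm I$.

The identity component $G_0$ of $G$ is a quotient of $K\times\T^l$ for some $l\ge0$ and some compact, connected and simply connected Lie group $K$. An irreducible representation of $G_0$ lifts to the product of an irreducible representation of $K$ and a character of $\T^l$.

Let $\pi_1,\dots,\pi_r$ be the fundamental representations of $K$, acting on $V_1,\dots,V_r$, with unit highest weight vectors $\xi_1,\dots,\xi_r$. For every irreducible representation $\pi$ of $K$ there are integers $\lambda_i\ge0$ such that $\pi$ is the subrepresentation of $\bigotimes_iV_i^{\otimes\lambda_i}$ generated by $\xi:=\bigotimes_i\xi_i^{\otimes\lambda_i}$. In particular,
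\begin{equation}\label{eq:cartan}
\ip{\pi(g)\xi}{\pi(h)\xi}=\prod_{i=1}^r\ip{\pi_i(g)\xi_i}{\pi_i(h)\xi_i}^{\lambda_i},\qquad g,h\in K.
\end{equation}

\subsection{Square-summable and uniformly bounded bases}
The next lemma is a form of Olevskii's absorption scheme, see \cite{O75,OP75} and its use in~\cite{B16}.

\begin{lemma}\label{lem:absorption}
Let $E$ be a real or complex Hilbert space of dimension $n$ with a second norm $\|\cdot\|$. If $E$ has an ONB $(e_j)$ with $\sum_j\|e_j\|^2\le S$, then it has an ONB $(f_j)$ with $\max_j\|f_j\|\le5\sqrt{S/n}$.
\end{lemma}

\begin{proof}
Rescale $\|\cdot\|$ so that $S=n$. Call $e_j$ large if $\|e_j\|^2>2$, and in that case define $r_j\in\N$ by $2^{r_j}<\|e_j\|^2\le2^{r_j+1}$. Since $\sum2^{r_j}\le n$, we can form disjoint groups, each consisting of one large vector $e_j$ and $2^{r_j}-1$ vectors that are not large.

In a group of size $2^r$ we change basis by the real orthogonal Haar matrix. One of its columns is constant and equal to $2^{-r/2}$, and we assign this column to the large vector. The other columns are indexed by the dyadic intervals $I\subset\{1,\dots,2^r\}$ with $|I|\ge2$. They have the entries $\pm|I|^{-1/2}$ on $I$ and zero elsewhere. Each row meets one interval of each length, so each new vector has norm at most $\sqrt2\,(1+\sum_{l\ge1}2^{-l/2})<5$. Vectors outside the groups are left unchanged.
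\end{proof}

\section{Square-summable bases from an entropy condition}\label{sec:entropy}

In this section we prove the sharpened passage from entropy to square-summable bases. It is convenient to express the entropy condition through the measure of small balls.

\begin{assumption}\label{ass:measure}
Let $V$ have dimension $d$, and let $\nu$ be a Borel probability measure on its unit sphere with support $O$. For some $a\ge1$ and $M\ge2$, the following hold:
\begin{enumerate}[label=(\roman*)]
\item\label{ass:iso} $\int|\ip{u}{x}|^2\dd\nu(x)=|u|^2/d$ for all $u\in V$, and
\item\label{ass:ball} $\nu(B(x,\epsilon))\ge(\epsilon/M)^a/d$ for all $x\in O$ and $\epsilon\in(0,1]$.
\end{enumerate}
\end{assumption}

By~\ref{ass:ball}, the set $O$ can be covered by $d(M/\epsilon)^a$ balls of radius $2\epsilon$. The factor $d$ does not appear in the following bound.

\begin{theorem}\label{thm:entropy}
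Let Assumption~\ref{ass:measure} hold with $M\le d$. Then every subspace $W\subset V$ with $\dim W\ge d/3$ has an ONB $(u_k)$ such that
\[
\sum_k\sup_{x\in O}|\ip{u_k}{x}|^2\le C\log M,
\]
where $C$ depends only on $a$.
\end{theorem}

A chaining argument will reduce the theorem to finitely many test vectors of the following kind.

\begin{assumption}\label{ass:tests}
Let $\theta\in(0,1]$, and let $Y$ be a finite family of vectors in a Hilbert space $W$, divided into subfamilies $Y_s$, $s\in\N$. For every $s$,
\[
|y|^2\le\theta/s\quad\text{for } y\in Y_s,\qquad\text{and}\qquad\sum_{y\in Y_s}|\ip uy|^2\le e^s|u|^2\quad\text{for } u\in W.
\]
\end{assumption}

We need two intermediate results. The first supplies a random unit vector that is small against all test vectors but has a share in every direction.

\begin{lemma}\label{lem:random}
There are absolute constants $c_0,C_0>0$ with the following property. If Assumption~\ref{ass:tests} holds and $\dim W=m\ge2$, there is a random unit vector $\zeta\in W$ such that
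\[
\max_{y\in Y}|\ip\zeta y|^2\le C_0\sqrt\theta/m
\]
almost surely, while for every unit vector $u\in W$,
\[
\E|\ip\zeta u|^2\ge c_0/m\qquad\text{and}\qquad\E|\ip\zeta u|^4\le C_0/m^2.
\]
\end{lemma}

\begin{proof}
Regard $W$ as a real space of dimension $N=2m\ge4$ with the inner product $(u,v):=\operatorname{Re}\ip uv$. Let $Y'$ be the family of the vectors $y$ and $iy$ for non-zero $y\in Y$. Note that $|\ip uy|^2=(u,y)^2+(u,iy)^2$.

The function
\[
\chi(t):=\big(1-(|t|-1)_+^3\big)_+^3
\]
is even, log-concave and of class $C^2$. It equals one on $[-1,1]$ and vanishes for $|t|\ge2$. Let $\phi:=-\log\chi$ on $(-2,2)$. For $b=|t|-1\in[0,1)$ we have
\[
\chi(t)\phi''(t)=27b^4(1-b^3)+18b(1-b^3)^2\le45.
\]
Put $\tau^2:=90\sqrt\theta$, and let $Z$ be a random vector in $W$ with density $f$ proportional to
\[
e^{-|z|^2/2}\prod_{y\in Y'}\chi\big((z,y)/\tau\big).
\]
On the set where $f>0$, this expression equals $e^{-U(z)}$ with $U(z):=|z|^2/2+\sum_{y\in Y'}\phi((z,y)/\tau)$.

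We first bound the Fisher information of $Z$. For $y\in Y'$, the density of $(Z,y)$ is proportional to $\chi(t/\tau)e^{-t^2/(2|y|^2)}h(t)$, where $h$ is even and, by Pr\'ekopa's theorem, log-concave. Comparing the integrands at $t+\tau$ and at $t$, we get
\[
\E\phi''\big((Z,y)/\tau\big)\le45\,\frac{\int_\tau^{2\tau}e^{-t^2/(2|y|^2)}h(t)\dd t}{\int_0^{\tau}e^{-t^2/(2|y|^2)}h(t)\dd t}\le45e^{-\tau^2/(2|y|^2)}.
\]
For a unit vector $u$, Assumption~\ref{ass:tests} now gives
\[
\E\partial_u^2U(Z)\le1+\frac{45}{\tau^2}\sum_{s\ge1}e^{s-\tau^2s/(2\theta)}\le1+\frac1{2\sqrt\theta}\sum_{s\ge1}e^{-44s/\sqrt\theta}\le2.
\]
The density $f$ is of class $C^2$ on $W$. Together with its first two derivatives, it decays rapidly at infinity and vanishes wherever $f=0$. Elsewhere, $\partial_u^2f=((\partial_uU)^2-\partial_u^2U)f$. Since $\int\partial_u^2f=0$, it follows that
\begin{equation}\label{eq:fisher}
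\E(\partial_uU(Z))^2=\E\partial_u^2U(Z)\le2.
\end{equation}

Next, we derive moment bounds. Integration by parts gives $\E\operatorname{div}F(Z)=\E(F(Z),\nabla U(Z))$ for smooth vector fields $F$ with bounded derivative. For $F(z)=(z,u)u$, the Cauchy--Schwarz inequality and~\eqref{eq:fisher} yield $\E(Z,u)^2\ge1/2$. For $F(z)=z/(|z|^2+\eta)$ with $\eta>0$, we have $\operatorname{div}F\ge(N-2)/(|z|^2+\eta)$ and $|F|^2\le1/(|z|^2+\eta)$. The same argument and the limit $\eta\to0$ yield
\[
\E|Z|^{-2}\le2N/(N-2)^2\le8/N.
\]
In the other direction, the density of $(Z,u)$ is the standard normal density times an even function that is non-increasing in $|t|$. Its even moments are therefore at most the standard normal ones. Applying these bounds to $u$ and $iu$, we obtain
\[
\E|\ip Zu|^2\ge1,\qquad\E|\ip Zu|^4\le12,\qquad\E|Z|^2\le N.
\]

Finally, let $\cA$ be the event $\{N/432\le|Z|^2\le432N\}$. By Markov's inequality, its complement has probability at most $9/432=1/48$. Hence
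\[
\E\big[|\ip Zu|^2\mathbf 1_{\cA}\big]\ge1-\sqrt{12/48}=1/2.
\]
Let $\zeta$ have the law of $Z/|Z|$ conditioned on $\cA$. Since $|\ip Zy|^2\le8\tau^2$ almost surely for all $y\in Y$, the three claims follow.
\end{proof}

The second result selects a basis one vector at a time. The lower bound in Lemma~\ref{lem:random} is used to make the test vectors shrink along the way.

\begin{proposition}\label{prop:greedy}
Let Assumption~\ref{ass:tests} hold with $\theta=1$ and $\dim W=n$. Suppose that $Y$ has at most $(2n)^b$ members, where $b\ge1$. Then $W$ has an ONB $(u_k)$ with
\[
\sum_k\max_{y\in Y}|\ip{u_k}y|^2\le C,
\]
where $C$ depends only on $b$.
\end{proposition}

\begin{proof}
Put $p:=\lceil b\log(2n)\rceil$, $\gamma:=c_0/2$ and $m_0:=\lceil C_0p/c_0\rceil$. If $n\le m_0$, then $n\lesssim1$ and any ONB will do. Otherwise we construct subspaces $W=W_n\supset W_{n-1}\supset\dots\supset W_{m_0}$ with $\dim W_m=m$, whose orthogonal projections $P_m$ satisfy
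\begin{equation}\label{eq:potential}
\Psi_m:=\sum_s\sum_{y\in Y_s}\big(s|P_my|^2\big)^p\le\exp\Big(p-\gamma p\sum_{l=m+1}^n\frac1l\Big).
\end{equation}
For $m=n$ this holds because $\Psi_n\le(2n)^b$.

If~\eqref{eq:potential} holds for $m$, the projected families $P_mY_s$ satisfy Assumption~\ref{ass:tests} in $W_m$ with
\[
\theta_m:=\min\Big(1,\ e\Big(\frac{m+1}{n+1}\Big)^\gamma\Big).
\]
Let $m>m_0$, and let $\zeta\in W_m$ be given by Lemma~\ref{lem:random}. Passing from $W_m$ to the orthogonal complement of $\zeta$ multiplies a non-zero $|P_my|^2$ by $1-t_y$, where $t_y:=|\ip\zeta{P_my}|^2/|P_my|^2$. Since $(1-t)^p\le1-pt+p^2t^2/2$ on $[0,1]$,
\[
\E(1-t_y)^p\le1-\frac{c_0p}m+\frac{C_0p^2}{2m^2}\le e^{-\gamma p/m}.
\]
Some realization $u_m$ of $\zeta$ therefore satisfies both $\max_y|\ip{u_m}y|^2\le C_0\sqrt{\theta_m}/m$ and $\Psi_{m-1}\le e^{-\gamma p/m}\Psi_m$, where $W_{m-1}:=W_m\cap u_m^\perp$. This completes the induction.

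Let $u_1,\dots,u_{m_0}$ be any ONB of $W_{m_0}$. Then
\[
\sum_{k=1}^n\max_{y\in Y}|\ip{u_k}y|^2\le m_0\theta_{m_0}+C_0\sum_{m=m_0+1}^n\frac{\sqrt{\theta_m}}m.
\]
The last sum is bounded by an absolute constant. The first term is $\lesssim1$ because $m_0\lesssim\log(2n)$.
\end{proof}

It remains to carry out the chaining. We chain through barycentres of balls instead of points of $O$, since barycentres inherit the second bound in Assumption~\ref{ass:tests} from the isotropy of $\nu$.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Put $n:=\dim W$, $\epsilon_j:=2^{-j}$, $\beta_j:=(\epsilon_j/M)^a$ and $L:=3+\lceil\log_2d\rceil$. For $3\le j\le L$, let $T_j$ be a maximal subset of $O$ with pairwise distances greater than $2\epsilon_j$. The balls $B(z,\epsilon_j)$, $z\in T_j$, are disjoint and have measure at least $\beta_j/d$, so $\#T_j\le d/\beta_j$.

Let $x_j(z)$ be the barycentre of $\nu$ on $B(z,\epsilon_j)$. Then $|x_j(z)|\le1$ and $|x_j(z)-z|\le\epsilon_j$. By Jensen's inequality and Assumption~\ref{ass:measure}\ref{ass:iso},
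\begin{equation}\label{eq:bessel}
\sum_{z\in T_j}|\ip u{x_j(z)}|^2\le\frac d{\beta_j}\int|\ip ux|^2\dd\nu(x)=\frac{|u|^2}{\beta_j}.
\end{equation}

For $j\ge4$ and $z\in T_j$, choose a parent $z^-\in T_{j-1}$ with $|z-z^-|\le4\epsilon_j$. Then $B(z,\epsilon_j)\subset B(z^-,1/2)$. On the larger ball $|\ip{z^-}x|\ge1/2$, so its measure is at most $4/d$ by Assumption~\ref{ass:measure}\ref{ass:iso}. Each parent thus has at most $4/\beta_j$ children. Define the links
\[
\ell_3(z):=x_3(z),\qquad\ell_j(z):=x_j(z)-x_{j-1}(z^-)\quad\text{for } j\ge4.
\]
By~\eqref{eq:bessel}, they satisfy
\[
|\ell_j(z)|\le8\epsilon_j,\qquad\sum_{z\in T_j}|\ip u{\ell_j(z)}|^2\le10\beta_j^{-2}|u|^2.
\]

Let $s_0:=\lceil(3a+4)\log M\rceil$. Since $M\ge2$, we have $10\beta_j^{-2}\epsilon_j^{-2}\le e^{js_0}$ for $j\ge3$. With $P$ the orthogonal projection onto $W$, put
\[
Y_{js_0}:=\Big(\frac{P\ell_j(z)}{8\epsilon_j\sqrt{js_0}}\Big)_{z\in T_j},\qquad3\le j\le L,
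\]
and let all other $Y_s$ be empty. Then Assumption~\ref{ass:tests} holds with $\theta=1$. As $M\le d\le3n$ and $2^L\le16d$, the family has at most $(2n)^b$ members for some $b$ depending only on $a$. Let $(u_k)$ be the ONB of Proposition~\ref{prop:greedy}.

Every $x\in O$ lies within $3\epsilon_L$ of some $x_L(z)$, and $x_L(z)$ is a sum of one link from each level. Consequently,
\[
\sup_{x\in O}|\ip{u_k}x|\le3\epsilon_L+\max_{y\in Y}|\ip{u_k}y|\sum_{j=3}^L8\epsilon_j\sqrt{js_0}\lesssim\frac1d+\sqrt{\log M}\,\max_{y\in Y}|\ip{u_k}y|.
\]
Squaring and summing over $k$ proves the theorem.
\end{proof}

\section{Localized bases of irreducible representations}\label{sec:localized}

In this section $K$ is a compact, connected and simply connected Lie group with Haar measure $\mu$, and $\sigma$ is the Haar measure of $\T$. We construct vectors whose orbits satisfy Assumption~\ref{ass:measure}\ref{ass:ball} with a constant $M$ that is bounded on average.

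\begin{theorem}\label{thm:orbits}
There are constants $a,C\ge1$, depending only on $K$, with the following property. Let $\pi$ be an irreducible unitary representation of $K$ on a space $V$ of dimension $d$. Then there are an ONB $(v_j)$ of $V$ and numbers $M_j\ge1$ with $\sum_jM_j\le Cd$ such that
\[
(\mu\otimes\sigma)\big\{(g,\omega)\in K\times\T:|\omega\pi(g)v_j-v_j|\le\epsilon\big\}\ge\frac1d\Big(\frac\epsilon{CM_j}\Big)^a
\]
for all $j$ and all $\epsilon\in(0,1]$.
\end{theorem}

The proof has two parts. We first show that a reproducing kernel concentrated near the diagonal gives rise to a localized ONB. We then apply this to the kernel of a highest weight vector and show that localized vectors have small orbits.

\subsection{Localization in a reproducing kernel Hilbert space}
Given a finite measurable partition $\cP$ of a probability space $X$, we call an operator on $L^2(X)$ \emph{$\cP$-diagonal} if it commutes with multiplication by $\mathbf1_A$ for all $A\in\cP$. The map
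\[
Q\mapsto Q_\cP:=\sum_{A\in\cP}\mathbf1_AQ\mathbf1_A
\]
is the orthogonal projection, in the Hilbert--Schmidt inner product, onto the $\cP$-diagonal operators.

\begin{lemma}\label{lem:rounding}
Let $Q$ be an orthogonal projection of finite rank $n$ on $L^2(X)$. There are a $\cP$-diagonal orthogonal projection $Q'$ of rank $n$ and a unitary operator $U\colon\ran Q'\to\ran Q$ such that
\[
\hs{(U-I)Q'}\le\hs{Q-Q'}\le\sqrt2\,\hs{Q-Q_\cP}.
\]
\end{lemma}

\begin{proof}
The operator $Q_\cP$ has finite rank and trace $n$, and $0\le Q_\cP\le I$. Its rank is therefore at least $n$. Choose an ONB of its range consisting of eigenvectors, each supported in one cell of $\cP$. Let $Q'$ project onto $n$ of them with the largest eigenvalues. By Ky Fan's principle,
\[
\trace(QQ')=\trace(Q_\cP Q')\ge\trace(Q_\cP Q)=\hs{Q_\cP}^2=n-\hs{Q-Q_\cP}^2.
\]
Since $\hs{Q-Q'}^2=2n-2\trace(QQ')$, this gives the second inequality.

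By the singular value decomposition, there are ONBs $(e_i')$ of $\ran Q'$ and $(e_i)$ of $\ran Q$ with $\ip{e_i'}{e_l}=s_i\delta_{il}$ and $s_i\in[0,1]$. Let $Ue_i':=e_i$. Then
\[
\hs{(U-I)Q'}^2=2\sum_i(1-s_i)\le2\sum_i(1-s_i^2)=\hs{Q-Q'}^2.\qedhere
\]
\end{proof}

We iterate this lemma from coarse partitions to fine ones.

\begin{proposition}\label{prop:localization}
Let $X$ be a probability space, let $\Phi\colon X\to\R^D$ be bounded and measurable, and put $\varrho(x,y):=|\Phi(x)-\Phi(y)|$. Let $H\subset L^2(X)$ have dimension $d$, and let $q$ be the integral kernel of the orthogonal projection $P$ onto $H$. Suppose that, for some $\Lambda\ge1$,
\[
\iint|q(x,y)|^2\varrho(x,y)\dd x\dd y\le\Lambda d.
\]
Then there are an ONB $(h_j)$ of $H$ and points $x_j\in X$ such that
\[
\sum_{j=1}^d\int|h_j(x)|^2\varrho(x,x_j)^{1/2}\dd x\le C\Lambda d,
\]
where $C$ depends only on $D$.
\end{proposition}

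\begin{proof}
Let $R_k:=100^k$, and choose $L\ge1$ with $\varrho\le R_L$ everywhere. For $t\in[0,R_L)^D$ and $0\le k<L$, let $\cP_k$ consist of the non-empty preimages under $\Phi$ of the cubes $t+R_k(z+[0,1)^D)$, $z\in\Z^D$. Put $\cP_L:=\{X\}$. These partitions are finite and nested, and the cells of $\cP_k$ have $\varrho$-diameter at most $\sqrt DR_k$.

Let $c_k:=\hs{P-P_{\cP_k}}$. Then $c_k^2$ is the integral of $|q|^2$ over the pairs separated by $\cP_k$. If $t$ is uniformly distributed, a pair $(x,y)$ is separated with probability at most $\sqrt D\varrho(x,y)/R_k$. The mean of $\sum_{k<L}25^kc_k^2$ is thus at most $2\sqrt D\Lambda d$, and we may fix $t$ so that
\begin{equation}\label{eq:cuts}
c_k\lesssim5^{-k}\sqrt{\Lambda d},\qquad0\le k<L.
\end{equation}

Starting from $Q_L:=P$, we define $\cP_k$-diagonal projections $Q_k$ of rank $d$ by downward induction. Given $Q_{k+1}$, apply Lemma~\ref{lem:rounding} separately in each cell of $\cP_{k+1}$, with the partition induced by $\cP_k$. This gives $Q_k$ and a unitary operator $U_k\colon\ran Q_k\to\ran Q_{k+1}$ that preserves support in each cell of $\cP_{k+1}$. With $\delta_k:=\hs{Q_k-P}$, we have
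\[
\hs{(U_k-I)Q_k}\le\hs{Q_k-Q_{k+1}}\le\sqrt2\,\hs{Q_{k+1}-(Q_{k+1})_{\cP_k}}\le\sqrt2\,(c_k+\delta_{k+1}).
\]
Hence $\delta_k\le(1+\sqrt2)\delta_{k+1}+\sqrt2c_k$, while $\delta_L=0$. Since $1+\sqrt2<5$, it follows from~\eqref{eq:cuts} that
\begin{equation}\label{eq:steps}
\delta_k+\hs{(U_k-I)Q_k}\lesssim5^{-k}\sqrt{\Lambda d}.
\end{equation}

Choose an ONB $(h_j^0)$ of $\ran Q_0$ such that each $h_j^0$ is supported in one cell of $\cP_0$, and pick $x_j$ in that cell. Put $h_j^{k+1}:=U_kh_j^k$ and $h_j:=h_j^L$. Then $(h_j^k)_j$ is an ONB of $\ran Q_k$, and $h_j^k$ is supported in the cell $A_{j,k}\in\cP_k$ that contains $x_j$. By~\eqref{eq:steps} and the triangle inequality,
\[
\sum_j\int_{X\setminus A_{j,k}}|h_j|^2\le\sum_j\|h_j-h_j^k\|_{L^2}^2\le\Big(\sum_{l=k}^{L-1}\hs{(U_l-I)Q_l}\Big)^2\lesssim25^{-k}\Lambda d.
\]
We have $\varrho(\cdot,x_j)^{1/2}\lesssim10^k$ on $A_{j,k}$. Splitting $X$ into $A_{j,0}$ and the sets $A_{j,k+1}\setminus A_{j,k}$, we bound the sum in the statement by a constant times $d+\Lambda d\sum_k10^k25^{-k}\lesssim\Lambda d$.
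\end{proof}

\subsection{Orbits of localized vectors}
Theorem~\ref{thm:orbits} is immediate for the trivial representation, so we assume that $\pi$ is non-trivial. We use the notation of Section~\ref{subsec:reps} and write $1$ for the identity of $K$.

Let $\Pi_i(g)$ be the orthogonal projection of $V_i$ onto the line through $\pi_i(g)\xi_i$, and define
\[
\Phi(g):=\big(\sqrt{\lambda_i/2}\;\Pi_i(g)\big)_{i=1}^r.
\]
With the Hilbert--Schmidt norm on each component, $\Phi$ takes values in a Euclidean space of dimension $D:=\sum_i(\dim V_i)^2$. This dimension does not depend on $\pi$, which is what makes our estimates uniform in the highest weight. The associated pseudometric is left-invariant and is given by
\begin{equation}\label{eq:metric}
\varrho(g,h)^2=\sum_{i=1}^r\lambda_i\big(1-|\ip{\pi_i(g)\xi_i}{\pi_i(h)\xi_i}|^2\big).
\end{equation}
From~\eqref{eq:cartan} we obtain
\begin{equation}\label{eq:kernel-bounds}
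1-\varrho(g,1)^2\le|\ip{\pi(g)\xi}\xi|^2\le e^{-\varrho(g,1)^2}.
\end{equation}
Write $B_R:=\{g\in K:\varrho(g,1)\le R\}$.

\begin{lemma}\label{lem:volume}
With constants depending only on $K$, we have
\begin{enumerate}[label=(\roman*)]
\item\label{vol:upper} $\mu(B_R)\lesssim R^D/d$ for $R\ge1$,
\item\label{vol:lower} $\mu(B_\delta)\gtrsim\delta^D/d$ for $\delta\in(0,1]$, and
\item\label{vol:moment} $d\int_K\varrho(g,1)|\ip{\pi(g)\xi}\xi|^2\dd\mu(g)\lesssim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $0<\delta\le R$. By volume comparison in $\R^D$, the set $B_R$ is covered by at most $(3R/\delta)^D$ $\varrho$-balls of radius $\delta$. These are left translates of $B_\delta$, so
\begin{equation}\label{eq:doubling}
\mu(B_R)\le(3R/\delta)^D\mu(B_\delta).
\end{equation}
By~\eqref{eq:schur}, the middle term of~\eqref{eq:kernel-bounds} has integral $1/d$. The lower bound in~\eqref{eq:kernel-bounds} gives $\mu(B_{1/2})\le4/(3d)$, and~\ref{vol:upper} follows from~\eqref{eq:doubling}. The upper bound in~\eqref{eq:kernel-bounds} and~\eqref{eq:doubling} give
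\[
\frac1d\le\sum_{l\ge1}e^{-(l-1)^2}\mu(B_l)\lesssim\delta^{-D}\mu(B_\delta),
\]
which is~\ref{vol:lower}. Finally, the left-hand side of~\ref{vol:moment} is at most $d\sum_{l\ge1}le^{-(l-1)^2}\mu(B_l)$, which is bounded by~\ref{vol:upper}.
\end{proof}

For $v\in V$, put $\hat v(g):=\sqrt d\,\ip v{\pi(g)\xi}$. By~\eqref{eq:schur}, the map $v\mapsto\hat v$ is a linear isometry of $V$ into $L^2(K)$. Its adjoint
\begin{equation}\label{eq:synthesis}
F\mapsto\sqrt d\int_KF(h)\pi(h)\xi\dd\mu(h)
\end{equation}
is a contraction that sends $\hat v$ back to $v$. The next lemma converts localization of $\hat v$ into a bound on the orbit of $v$.

\begin{lemma}\label{lem:displacement}
There are constants $a,C\ge1$, depending only on $K$, with the following property. Let $v\in V$ be a unit vector, $g_0\in K$ and $M\ge1$, and suppose that
\[
\int_K|\hat v(h)|^2\varrho(h,g_0)^{1/2}\dd\mu(h)\le M.
\]
Then, for all $\epsilon\in(0,1]$,
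\[
(\mu\otimes\sigma)\big\{(g,\omega):|\omega\pi(g)v-v|\le\epsilon\big\}\ge\frac1d\Big(\frac\epsilon{CM}\Big)^a.
\]
\end{lemma}

\begin{proof}
Replacing $v$ by $\pi(g_0)^{-1}v$ changes the set in question by a conjugation, which preserves $\mu$. We may thus assume that $g_0=1$. The rest of the proof has three steps.

First, we truncate $v$. Let $R:=(16M/\epsilon^2)^2$, and let $v'$ be the image of $\hat v\mathbf1_{B_R}$ under~\eqref{eq:synthesis}. By Markov's inequality, $|v-v'|\le\epsilon/4$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:volume}\ref{vol:upper}, there is a constant $C_1\ge1$ such that
\begin{equation}\label{eq:mass}
\sqrt d\int_{B_R}|\hat v|\dd\mu\le\sqrt{d\,\mu(B_R)}\le C_1R^{D/2}.
\end{equation}

Second, we single out a large set of group elements. For $\delta\in(0,1]$, let
\[
S_\delta:=\{g\in B_\delta:\|\pi_i(g)-I\|\le\delta\text{ for }i=1,\dots,r\},
\]
where $\|\cdot\|$ is the operator norm. The map $(\pi_1,\dots,\pi_r)$ takes values in a fixed bounded subset of a real vector space of dimension $2D$. We can therefore divide $B_{\delta/2}$ into $\lesssim\delta^{-2D}$ Borel sets, on each of which every $\pi_i$ varies by at most $\delta$. Let $A$ be one of largest measure, and let $g_1\in A$. Then $g_1^{-1}A\subset S_\delta$, so Lemma~\ref{lem:volume}\ref{vol:lower} gives
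\begin{equation}\label{eq:S-measure}
\mu(S_\delta)\gtrsim\delta^{3D}/d.
\end{equation}

Third, we show that an element $g\in S_\delta$ nearly fixes all the vectors $\pi(h)\xi$, $h\in B_R$, up to one common phase. Fix such $g$ and $h$ and an index $i$ with $\lambda_i\ge1$. Write
\[
\Gamma:=\pi_i(g),\qquad\alpha_i:=\ip{\Gamma\xi_i}{\xi_i},\qquad w_i:=\pi_i(h)\xi_i=c\,\xi_i+z,
\]
where $z\perp\xi_i$ and $|c|\le1$. By~\eqref{eq:metric}, we have $|z|^2\le R^2/\lambda_i$ and
\[
|(\Gamma-\alpha_i)\xi_i|^2=|(\Gamma-\alpha_i)^*\xi_i|^2=1-|\alpha_i|^2\le\delta^2/\lambda_i.
\]
Moreover, $\ip{(\Gamma-\alpha_i)\xi_i}{\xi_i}=0$ and $\|\Gamma-\alpha_i\|\le2\delta$. Expanding $\ip{(\Gamma-\alpha_i)w_i}{w_i}$, we find
\[
|\ip{\Gamma w_i}{w_i}-\alpha_i|\le\frac{2\delta|z|}{\sqrt{\lambda_i}}+2\delta|z|^2\le\frac{4\delta R^2}{\lambda_i}.
\]
All factors in~\eqref{eq:cartan} have modulus at most one. With $\alpha:=\ip{\pi(g)\xi}\xi=\prod_i\alpha_i^{\lambda_i}$, a telescoping sum therefore gives
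\[
|\ip{\pi(g)\pi(h)\xi}{\pi(h)\xi}-\alpha|\le4r\delta R^2.
\]
Choose $\omega_g\in\T$ with $\omega_g\alpha=|\alpha|$. This choice does not depend on $h$, and $|\alpha|\ge1-\delta^2$ by~\eqref{eq:kernel-bounds}. Hence
\begin{equation}\label{eq:common-phase}
|\omega_g\pi(g)\pi(h)\xi-\pi(h)\xi|^2\le2\delta^2+8r\delta R^2\le10r\delta R^2.
\end{equation}

To conclude, take $\delta:=\epsilon^2/(160\,rC_1^2R^{D+2})$. By~\eqref{eq:mass} and~\eqref{eq:common-phase}, we have $|\omega_g\pi(g)v'-v'|\le\epsilon/4$ for $g\in S_\delta$. It follows that $|\omega\pi(g)v-v|\le\epsilon$ whenever $g\in S_\delta$ and $|\omega-\omega_g|\le\epsilon/4$. By~\eqref{eq:S-measure} and Fubini's theorem, the measure in the statement is $\gtrsim\epsilon\delta^{3D}/d$. Since $\delta$ is bounded from below by a constant times a fixed power of $\epsilon/M$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:orbits}]
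The orthogonal projection onto $H:=\{\hat v:v\in V\}\subset L^2(K)$ has the kernel $q(g,h)=d\ip{\pi(h)\xi}{\pi(g)\xi}$. By left-invariance and Lemma~\ref{lem:volume}\ref{vol:moment}, Proposition~\ref{prop:localization} applies with $\Lambda\lesssim1$. It gives an ONB $(v_j)$ of $V$ and points $g_j\in K$ such that the numbers
\[
M_j:=1+\int_K|\hat v_j(h)|^2\varrho(h,g_j)^{1/2}\dd\mu(h)
\]
have sum $\lesssim d$. Now apply Lemma~\ref{lem:displacement} to each $v_j$.
\end{proof}

\section{Uniformly bounded Peter--Weyl bases}\label{sec:main}

We now combine Theorems~\ref{thm:entropy} and~\ref{thm:orbits} to obtain the main result, and then return to covariance kernels.

\begin{theorem}\label{thm:main}
For every compact Lie group $G$ there is a constant $C_G<\infty$ such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item\label{main:complex} For every irreducible unitary representation $\pi$ of $G$, the space $\cM_\pi$ has an ONB of functions bounded by $C_G$.
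\item\label{main:real} For every such $\pi$, the space $\cM_\pi+\cM_{\bar\pi}$ has an ONB of real-valued functions bounded by $C_G$.
\item\label{main:laplace} The space $L^2(G)$ has an ONB of real-valued functions bounded by $C_G$ that are eigenfunctions of the Laplacian of every bi-invariant Riemannian metric on $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\pi$ act on $V$, and let $d:=\dim V$. Decompose $V$ into an orthogonal sum of subspaces that are irreducible under $G_0$. Each of them is irreducible under the group $K$ of Section~\ref{subsec:reps}. Applying Theorem~\ref{thm:orbits} to each summand, we obtain an ONB $(v_j)_{j=1}^d$ of $V$ and numbers $M_j\ge1$ with $\sum_jM_j\lesssim d$.

Let $\nu_j$ be the law of $\omega\pi(g)v_j$, where $(g,\omega)$ has the Haar distribution on $G\times\T$. Its support is the orbit of $v_j$ under $G\times\T$, and Assumption~\ref{ass:measure}\ref{ass:iso} holds by~\eqref{eq:schur}. To check Assumption~\ref{ass:measure}\ref{ass:ball}, it suffices by invariance to consider balls centred at $v_j$. The event $g\in G_0$ has probability $1/[G:G_0]$. Conditioned on this event, $\omega\pi(g)v_j$ has the same law as for $(g,\omega)$ drawn from $K\times\T$, because the character of $\T^l$ is absorbed by $\omega$. As the summand containing $v_j$ has dimension at most $d$, we get
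\[
\nu_j(B(v_j,\epsilon))\ge\frac1{[G:G_0]\,d}\Big(\frac\epsilon{CM_j}\Big)^a,\qquad\epsilon\in(0,1].
\]
Thus Assumption~\ref{ass:measure} holds with $M=2C[G:G_0]M_j$.

Let $W\subset V$ be a subspace with $\dim W\ge d/3$. For each $j$, it has an ONB $(u_{jk})_k$ with
\[
\sum_k\sup_{g\in G}|\ip{u_{jk}}{\pi(g)v_j}|^2\lesssim M_j.
\]
Indeed, this follows from Theorem~\ref{thm:entropy} if $M\le d$, and it holds for any ONB if $M>d$. By~\eqref{eq:schur}, the functions $f_{jk}:=f_{u_{jk},v_j}$ form an ONB of
\[
F_W:=\operatorname{span}\{f_{u,v}:u\in W,\ v\in V\},
\]
and they satisfy
\begin{equation}\label{eq:total}
\sum_{j,k}\|f_{jk}\|_\infty^2\lesssim d\sum_jM_j\lesssim d^2.
\end{equation}
For $W=V$ we have $F_W=\cM_\pi$, which has dimension $d^2$. Lemma~\ref{lem:absorption} now proves~\ref{main:complex}.

We turn to~\ref{main:real}. If a space $F\subset L^2(G)$ is orthogonal to its complex conjugate $\overline F$, an ONB $(f)$ of $F$ gives the real ONB $(\sqrt2\operatorname{Re}f,\sqrt2\operatorname{Im}f)$ of $F\oplus\overline F$. This settles the case where $\bar\pi$ is not equivalent to $\pi$.

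Suppose instead that they are equivalent. If $d=1$, then $\pi$ is a character with values $\pm1$ and there is nothing to prove. Let $d\ge2$, and let $J$ be as in Section~\ref{subsec:reps}. There is a subspace $W$ of dimension $\lfloor d/2\rfloor\ge d/3$ with $W\perp JW$. If $J^2=I$, take the span of the vectors $e_{2k-1}+ie_{2k}$, where $(e_k)$ is an ONB fixed by $J$. If $J^2=-I$, take the span of $e_1,\dots,e_{d/2}$, where $(e_k,Je_k)_{k\le d/2}$ is an ONB.

Since $\overline{f_{u,v}}=f_{Ju,Jv}$, the space $\overline{F_W}=F_{JW}$ is orthogonal to $F_W$. By~\eqref{eq:total}, the sum $F_W\oplus F_{JW}$ has a real ONB whose squared supremum norms add up to $\lesssim d^2$. If $d$ is even, this sum is all of $\cM_\pi$. If $d$ is odd, its orthogonal complement in $\cM_\pi$ is $\{f_{u_0,v}:v\in V\}$ for a unit vector $u_0$. The complement is invariant under conjugation, so it has a real ONB. This consists of $d$ functions bounded by $\sqrt d$ and adds at most $d^2$ to the sum. In both cases, Lemma~\ref{lem:absorption}, applied to the real-valued functions in $\cM_\pi$, proves~\ref{main:real}.

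Finally, the Laplacian of a bi-invariant metric commutes with translations and with complex conjugation. It therefore acts on $\cM_\pi+\cM_{\bar\pi}$ as a real scalar. Part~\ref{main:laplace} follows from~\ref{main:real} and the Peter--Weyl theorem.
\end{proof}

\begin{remark}\label{rem:constant}
The constant must depend on the group. For $G=\mathrm U(n)$ and $f(g)=\trace(Ag)$, the norm $\|f\|_\infty$ equals the trace norm of $A$, while $\|f\|_{L^2}=\hs A/\sqrt n$. Hence $C_{\mathrm U(n)}\ge\sqrt n$.
\end{remark}

\begin{corollary}\label{cor:kernels}
Let $q$ be a real, continuous, symmetric and positive semidefinite kernel on $G$ that is invariant under simultaneous left or right translation of its arguments. Then its reproducing kernel Hilbert space has an ONB $(e_j)$, consisting of eigenfunctions of the integral operator of $q$, with
\[
\sum_j\|e_j\|_\infty^2\le C_G^2\,q(1,1).
\]
\end{corollary}

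\begin{proof}
The integral operator acts as a non-negative scalar on each space $\cM_\pi+\cM_{\bar\pi}$. It is thus diagonal in the basis $(\varphi_j)$ obtained from Theorem~\ref{thm:main}\ref{main:real}, with eigenvalues $\kappa_j\ge0$, say. By Mercer's theorem, $\sum_j\kappa_j=q(1,1)$, and the functions $e_j:=\sqrt{\kappa_j}\varphi_j$ with $\kappa_j>0$ form an ONB of the reproducing kernel Hilbert space.
\end{proof}

\begin{remark}
The bound is optimal up to the constant, since $\sum_je_j(1)^2=q(1,1)$ for every ONB. It cannot be reached through boundedness of the Gaussian field with covariance $q$. Already on the circle, that field may have unbounded paths, see~\cite{MP81}.
\end{remark}

\section{Discussion and future research}\label{sec:discussion}

We close by placing the methods in context and by stating what they do not achieve.

Theorem~\ref{thm:main} answers the question of~\cite{TZ02} for all bi-invariant metrics on compact Lie groups. To our knowledge, it gives the first irreducible compact symmetric spaces of rank at least two with a uniformly bounded eigenfunction basis. For $\mathrm{SU}(2)$ the conclusion is already contained in~\cite{HWZZ26}. Unlike the formulas of \cite{B85,B16,WZZ26} for holomorphic polynomials, our bases are not explicit.

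The use of entropy to control the sum~\eqref{eq:square-sum} is taken from~\cite{BLDP22}. The selection of one vector at a time follows the pattern of~\cite{KS80}, and the chaining is a variant of Dudley's~\cite{D67}. Densities that vanish at the boundary of a convex body and have small Fisher information have recently been used in discrepancy theory, see \cite{SV26,AS26}. In Lemma~\ref{lem:random} we combine this device with the Cram\'er--Rao inequality. Proposition~\ref{prop:localization} is related to the theory of localized Wannier functions~\cite{MV97}, and Lemma~\ref{lem:rounding} to the orthogonalization of operator-valued measures in~\cite{S22}. What makes these tools effective on groups is the decomposition of $\cM_\pi$ along localized vectors, together with the orbit estimate of Lemma~\ref{lem:displacement}.

The proof relies on the freedom to choose the vectors $v_j$, and this freedom shrinks on a homogeneous space $G/H$. For $S^2=\mathrm{SU}(2)/\T$ only the vector of weight zero is available. Its orbit has covering numbers of order $d^2$, and Theorem~\ref{thm:entropy} then gives nothing beyond the random bound $\sqrt{\log d}$. We therefore make no progress on $S^2$, and we do not determine which other compact symmetric spaces have bounded eigenfunction bases. The growth of the best constant $C_G$ with the dimension of $G$ is also left open, since the value our proof gives is far above the lower bound in Remark~\ref{rem:constant}.

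\end{document}
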